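\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tH}{\tilde{\mathcal H}^1}
\newcommand{\tE}{\tilde{\mathcal E}}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\rel}{\rightsquigarrow}
\newcommand{\inn}{\mathrm{in}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
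\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Stable manifolds of Yang-Mills fields on Schwarzschild]{Stable manifolds and connecting orbits of the stationary $SU(2)$ Yang-Mills fields on the exterior of the Schwarzschild black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H\"afner and Huneau proved that the stationary solutions $W_n$, $n\ge1$, of the spherically symmetric, purely magnetic $SU(2)$ Yang-Mills equations on the Schwarzschild metric are nonlinearly unstable. We determine the outcome of this instability in the whole energy space. The data which relax to $W_n$ form a connected smooth submanifold of codimension exactly $n$. Its closure is obtained by adding all the stable sets of higher codimension. In particular an open dense set of data relaxes to zero curvature. There is a connecting orbit from $W_n$ to $W_k$, or to $-W_k$, if and only if $k<n$.
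\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}
Outside a Schwarzschild black hole, a spherically symmetric and purely magnetic $SU(2)$ Yang-Mills field is described by one real function $W$, which solves
\begin{equation}\label{YM}
\ddot W-W''+PW(W^2-1)=0,\qquad P=\frac{1-\frac{2m}{r}}{r^2}.
\end{equation}
The constant solutions are $\pm W_0=\pm1$, which have zero curvature, and $W_\infty=0$. For each $n\ge1$ there is also a stationary solution $W_n$ with $n$ zeros. The main theorem of H\"afner and Huneau \cite{HH} says that $W_n$ is unstable: some neighborhood of $W_n$ in the energy space is left by a sequence of solutions whose data tend to $W_n$. In this paper we determine which perturbations leave, and where they can go.

Global existence for Yang-Mills fields is due to Eardley and Moncrief \cite{EM} in flat space and to Chru\'sciel and Shatah \cite{CS} on curved spacetimes. Ghanem and H\"afner \cite{GH} proved decay for the solutions of \eqref{YM} with small energy. For large data, Bizo\'n, Rostworowski and Zengino\u{g}lu \cite{BRZ} found the following picture numerically. The solution $W_n$ has $n$ unstable modes, generic solutions relax to $\pm1$, and the two basins of attraction are separated by a codimension one stable manifold of $\pm W_1$. We prove this picture and extend it to every codimension. Related models are studied in \cite{BK} and \cite{KM}.

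The closest rigorous results concern the defocusing energy critical wave equation with a potential on $\R^3$. Building on \cite{JLX}, Jia, Liu, Schlag and Xu \cite{JLSX1}, \cite{JLSX2} showed that for generic potentials the data scattering to an unstable steady state form a connected $C^1$ manifold of finite codimension; see also \cite{DY}. We borrow their idea, a version of the one-pass theorem of Nakanishi and Schlag \cite{NS}, that a solution which leaves a steady state radiates too much energy to come back. They work with finitely many steady states and use scattering and dispersive estimates. Whether their manifolds are closed is asked in \cite{JLSX1}.

Equation \eqref{YM} has infinitely many stationary solutions, which accumulate at one of infinite index. We replace the dispersive estimates by a weighted energy which decreases to the energy of the final state. It is a relative of the inward energy of Shen \cite{Sh}. We then compute the closures of the manifolds and find the connecting orbits by an argument of Lusternik-Schnirelmann type. The resulting graph of connections is the one known for the parabolic Chafee-Infante equation \cite{He}.

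Section \ref{Sec2} contains an abstract invariant manifold theorem for one dimensional wave equations. In Section \ref{Sec3} we combine it with global arguments to treat \eqref{YM}. The stationary solutions are classified in the appendix.

\subsection{The exterior of the Schwarzschild black hole}
On $\R_t\times\{r>2m\}\times S^2$ the metric is
\[
\Big(1-\frac{2m}r\Big)(-dt^2+dx^2)+r^2(d\theta^2+\sin^2\theta\,d\phi^2),\qquad \frac{dr}{dx}=1-\frac{2m}r .
\]
A dot stands for $\partial_t$ and a prime for $\partial_x$. By scaling we take $2m=1$, and we put $x=0$ at $r=3/2$. Then
\begin{equation}\label{P}
\frac{P'}P=\frac{3-2r}{r^2},\qquad xP'\le0,\qquad \int_\R P\,dx=1,\qquad P\lesssim\min(e^x,\langle x\rangle^{-2}).
\end{equation}
As $x\to+\infty$ we have $x^2P\to1$ and $xP'/P\to-2$.

\subsection{The initial value problem for the purely magnetic Ansatz}
Let $\tau_1,\tau_2,\tau_3$ be a basis of $su(2)$ with $[\tau_1,\tau_2]=\tau_3$ and cyclic permutations. The connection
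\[
A=-W\tau_1\,d\theta+(\cos\theta\,\tau_3-W\sin\theta\,\tau_2)\,d\phi
\]
solves the Yang-Mills equations exactly when $W$ solves \eqref{YM}, see \cite{GH}.

We use the spaces of \cite{HH}. Put $L^q_P=L^q(\R,P\,dx)$, and let $\cH^1$ and $\tH$ be the completions of $C_0^\infty(\R)$ for the norms
\[
\|u\|_{\cH^1}^2=\|u'\|_{L^2}^2+\|u\|_{L^4_P}^2,\qquad \|u\|_{\tH}^2=\|u'\|_{L^2}^2+\|u\|_{L^2_P}^2 .
\]
By Hardy's inequality the second norm is equivalent to $\|u'\|_{L^2}+|u(0)|$, and each space consists of all $u\in H^1_{loc}$ of finite norm. We set
\[
X=H^1\times L^2\ \subset\ \cE=\cH^1\times L^2\ \subset\ \tE=\tH\times L^2,\qquad |u|_*=\sup P^{1/4}|u| .
\]
The space $\cE$ is the space of finite energy data. We have
\begin{equation}\label{sob}
|u|_*\lesssim\|u\|_{\tH},\qquad \sup P^{1/6}|u|\lesssim\|u\|_{\cH^1}.
\end{equation}
The first bound follows from $|u(x)|\lesssim\langle x\rangle^{1/2}\|u\|_{\tH}$. For the second, $P$ is monotone on each half line, so $|u(x)|^3\le|u(0)|^3+3P(x)^{-1/2}\|u\|^2_{L^4_P}\|u'\|_{L^2}$. By \eqref{sob}, weak convergence in $\cH^1$ implies convergence for $|\cdot|_*$.

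\begin{proposition}\label{flow}
Equation \eqref{YM} defines a continuous flow $S(t)$, $t\in\R$, of odd $C^\infty$ diffeomorphisms of $\cE$. It preserves the energy
\[
E(W,\dot W)=\int\dot W^2+(W')^2+\frac P2(W^2-1)^2\,dx .
\]
If $\psi^j\wk\psi$ in $\cE$, then the solutions converge locally uniformly on $\R^2$, and $S(t)\psi^j\wk S(t)\psi$ for all $t$.
\end{proposition}

\begin{proof}
Free waves preserve $\|\dot u\|^2_{L^2}+\|u'\|^2_{L^2}$, and $u(t)-u(0)$ is continuous with values in $H^1$. They therefore define a $C^0$ group on each of $X,\cE,\tE$. The nonlinearity is a continuous polynomial map from $\tH$ to $L^2$, since $\|Pu_1u_2u_3\|_{L^2}\le|u_1|_*|u_2|_*\|u_3\|_{L^2_P}$. Picard iteration gives local solutions which depend smoothly on the data. Conservation of $E$ follows by approximation with $C_0^\infty$ data, and $E$ controls the norm, so the solutions are global. Solutions of bounded energy are locally equicontinuous on $\R^2$. The last claim follows by passing to the limit in d'Alembert's formula and using uniqueness.
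\end{proof}

\subsection{Energies}
For $\psi=(W,\dot W)$ we introduce the densities
\[
U=\frac P2(W^2-1)^2,\qquad e=\dot W^2+(W')^2+U,\qquad p=2\dot WW',
\]
and the density $e_\inn=\frac12(\dot W+\sgn(x)W')^2+U$, which omits the outgoing waves. Since $E$ is conserved, relaxation has to be measured modulo such waves.

\begin{definition}
Let $\|(u,v)\|_\inn=\|u\|_{L^4_P}+\|u'\|_{L^2_P}+\|v+\sgn(x)u'\|_{L^2}$. We write $\psi^j\rel\psi$ if $\psi^j$ is bounded in $\cE$ and $\|\psi^j-\psi\|_\inn\to0$.
\end{definition}

For a bounded sequence this is equivalent to convergence in $H^1_{loc}\times L^2_{loc}$ together with
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{j\to\infty}\int_{|x|>R}e_\inn(\psi^j)=0 .
\end{equation}
It implies weak convergence in $\cE$.

If $F$ and $\tilde F$ are the curvatures associated to $W$ and $\tilde W$, the Yang-Mills energy of their difference is
\[
E^{(\partial_t)}(F-\tilde F)=\int(\partial_tW-\partial_t\tilde W)^2+(W'-\tilde W')^2+\frac P2(W^2-\tilde W^2)^2\,dx .
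\]

\subsection{Main result}
We take the following fact from \cite[Theorem 2]{HH}, whose proof adapts \cite{SWY}. For every $n\ge1$ there is a smooth stationary solution $W_n$ with $|W_n|\le1$ and exactly $n$ zeros, such that $W_n(-\infty)=a_n\in(0,1)$ and $W_n(+\infty)=(-1)^n$. For $0\le n\le\infty$ we put $\Psi_n=(W_n,0)$ and $E_n=E(\Psi_n)$. Two preliminary results identify the possible final states.

\begin{theorem}\label{thstat}
The stationary solutions of finite energy are exactly the $\pm W_n$, $0\le n\le\infty$. Moreover $W_n\to0$ in $\cH^1$ as $n\to\infty$, and $E_n<E_\infty=\frac12$ for finite $n$.
\end{theorem}

\begin{theorem}\label{threl}
For every $\psi\in\cE$ there is a stationary solution $W_*$ such that $S(t)\psi\rel(W_*,0)$ as $t\to+\infty$. Moreover, for every $\theta<1$,
\[
\lim_{t\to+\infty}\int_{|x|<\theta t}\dot W^2+(W'-W_*')^2\,dx=0 .
\]
\end{theorem}

Thus $\cE$ is the disjoint union of the invariant sets
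\[
\cM_n^\pm=\{\psi:\ S(t)\psi\rel\pm\Psi_n\}\quad(0\le n<\infty),\qquad \cM_\infty=\{\psi:\ S(t)\psi\rel0\}.
\]
We write $\cM_n=\cM_n^+\cup\cM_n^-$ and $\cM_{\le n}=\cM_0\cup\dots\cup\cM_n$.

\begin{theorem}[Main Theorem]\label{Mainth}\
\begin{enumerate}
\item For $0\le n<\infty$, the sets $\cM_n^\pm$ are connected embedded $C^\infty$ submanifolds of $\cE$ of codimension $n$. The set $\cM_\infty$ is closed, and for every $d$ it is covered by countably many $C^1$ submanifolds of codimension $d$.
\item We have $0=E_0<E_1<E_2<\cdots$, and for $0\le k<\infty$ the closure of $\cM_k^\pm$ in $\cE$ is
\[
\overline{\cM_k^\pm}=\cM_k^\pm\cup\bigcup_{k<n\le\infty}\cM_n .
\]
In particular $\cM_0$ is open and dense, and $\cE\setminus\cM_0$ is the common boundary of $\cM_0^+$ and $\cM_0^-$.
\item Let $0\le k<n<\infty$. Every $n$-dimensional $C^1$ submanifold of $\cE$ which meets $\cM_n$ transversally at some point meets both $\cM_k^+$ and $\cM_k^-$.
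\item Let $n<\infty$, $k\le\infty$, and fix a sign. There is a nonstationary solution with
\[
\lim_{t\to-\infty}\|S(t)\psi-\Psi_n\|_\cE=0,\qquad S(t)\psi\rel\pm\Psi_k\quad(t\to+\infty)
\]
if and only if $k<n$.
\end{enumerate}
\end{theorem}

Let $F_n$ be the curvature of $W_n$ and $F(t)$ that of $S(t)\psi$.

\begin{corollary}\label{cor}
For all $\psi$ in the open dense set $\cM_0$ and all $1\le n\le\infty$,
\[
\liminf_{t\to+\infty}\|S(t)\psi-\Psi_n\|_\cE^2\ge E(\psi),\qquad \lim_{t\to+\infty}E^{(\partial_t)}(F(t)-F_n)=E(\psi)+E_n .
\]
\end{corollary}

\begin{remark}
Letting $\psi\to\Psi_n$ in $\cM_0$ gives the main theorem of \cite{HH} and its corollary. The instability now holds for every stationary solution of finite nonzero energy, for generic perturbations and for all large times. The constant $\epsilon_0$ in that theorem can be any number below $\sqrt{E_1}$, independently of $n$.
\end{remark}

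\begin{remark}
By (3), a curve which crosses $\cM_1$ transversally passes from one vacuum basin to the other, as observed in \cite{BRZ}. One can also apply (3) to a small affine disc through $\Psi_n$ with directions in $C_0^\infty\times C_0^\infty$. Hence each $\pm W_k$, $k<n$, is reached from arbitrarily small smooth compactly supported perturbations of $W_n$.
\end{remark}

\begin{remark}
All statements concern the purely magnetic Ansatz. We do not claim that the outgoing radiation is asymptotic to a free wave in the norm of $\cE$, and the proofs do not need this.
\end{remark}

\section{Abstract setting}\label{Sec2}

\subsection{Abstract result}
We study in $\tE$ the equation
\begin{equation}\label{AWE}
\ddot u+\cA u=N(u),\qquad \cA=-\partial_x^2+V,
\end{equation}
where $\cA$ is selfadjoint on $L^2$ with domain $H^2$. Fix $d\ge1$ and assume:
\begin{itemize}
\item[(HV)] $V$ is continuous, $|V|\lesssim P$, and $\cA$ has at least $d$ negative eigenvalues.
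\item[(HN)] $N\in C^\infty(\tH;L^2)$, $N(0)=0$, $DN(0)=0$, each $D^lN$ with $l\ge1$ is bounded, and $\|DN\|\le\epsilon$. Moreover $N(u_j)\wk0$ whenever $u_j\wk0$.
\end{itemize}
The essential spectrum of $\cA$ is $[0,\infty)$. Since $V\in L^1$, the negative eigenvalues $-\lambda_1^2<-\lambda_2^2<\cdots$ (with $\lambda_i>0$) are simple. At each end, the normalized eigenfunction $\phi_i$ is asymptotic to a nonzero multiple of $e^{-\lambda_i|x|}$. If there are exactly $d$ negative eigenvalues, we put $\lambda_{d+1}=0$. For $i\le d$ let
\[
\mathbf e_i=(\phi_i,\lambda_i\phi_i),\qquad \alpha_i(u,v)=\tfrac12\langle u+\lambda_i^{-1}v,\phi_i\rangle .
\]
The map $\alpha=(\alpha_1,\dots,\alpha_d)$ is continuous on $\tE$, and $\Pi\psi=\sum\alpha_i(\psi)\mathbf e_i$ is a projection. Let $Y$ be its kernel.

\begin{theorem}\label{thabs}
Let $\ell\ge1$ be an integer and $\lambda_{d+1}<\eta<\lambda_d/\ell$. For $\epsilon$ small enough the following holds.
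\begin{enumerate}
\item There is $g\in C^\ell(Y;\R^d)$ such that the solution of \eqref{AWE} with data $\psi$ is $O(e^{\eta t})$ in $\tE$ as $t\to+\infty$ if and only if $\alpha(\psi)=g((1-\Pi)\psi)$. Such a solution satisfies
\begin{equation}\label{alpha}
\alpha_i(u(t),\dot u(t))=-\frac1{2\lambda_i}\int_t^\infty e^{\lambda_i(t-s)}\langle N(u(s)),\phi_i\rangle\,ds .
\end{equation}
We have $g(0)=0$ and $\|Dg\|\le C\epsilon$, with $C$ independent of $N$. If $y_j\wk0$, then $g(y_j)\to0$.
\item There is a $C^1$ map $\sigma$ from a neighborhood of $0\in\R^d$ to $X$, with $\sigma(0)=0$ and $\partial_i\sigma(0)=\mathbf e_i$, such that the solution with data $\sigma(c)$ is $O(|c|e^{\eta t})$ in $X$ for $t\le0$.
\end{enumerate}
\end{theorem}

The proof is the classical Lyapunov-Perron method. The only point specific to our setting is a linear estimate in the homogeneous space $\tE$.

\subsection{The wave equation as a first order equation}
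With $\psi=(u,\dot u)$, $L(u,v)=(v,-\cA u)$ and $\cN(\psi)=(0,N(u))$, equation \eqref{AWE} reads $\dot\psi=L\psi+\cN(\psi)$. The operator $L$ is a bounded perturbation of the free generator, so it generates a group on $\tE$ and on $X$. This group commutes with $\Pi$, and $e^{tL}\mathbf e_i=e^{\lambda_it}\mathbf e_i$.

\begin{lemma}\label{lin}
If $\nu>\lambda_{d+1}$, then $\|e^{tL}(1-\Pi)\|\le C_\nu e^{\nu t}$ for $t\ge0$, both on $\tE$ and on $X$.
\end{lemma}

\begin{proof}
By density we may take data $(u_0,u_1)\in Y\cap(H^2\times H^1)$. Their components along $(\phi_i,-\lambda_i\phi_i)$, $i\le d$, decay. We may thus assume that $u_0,u_1$ are orthogonal to $\phi_1,\dots,\phi_d$. On this subspace $\cA\ge-\lambda_{d+1}^2$, and
\[
\dot u(t)=\cos(t\sqrt\cA)u_1-\frac{\sin(t\sqrt\cA)}{\sqrt\cA}\,\cA u_0 .
\]
For $z\ge-\lambda_{d+1}^2$ we have $|\cos(t\sqrt z)|+\langle z\rangle^{1/2}|\sin(t\sqrt z)/\sqrt z|\lesssim(1+t)e^{\lambda_{d+1}t}$. Also
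\[
\|\langle\cA\rangle^{-1/2}\cA u_0\|_{L^2}\lesssim\|\cA u_0\|_{H^{-1}}\lesssim\|u_0\|_{\tH}.
\]
The spectral theorem and an integration in time give
\[
\|\dot u(t)\|_{L^2}+\|u(t)-u_0\|_{L^2}\lesssim(1+t)^2e^{\lambda_{d+1}t}\|(u_0,u_1)\|_{\tE}.
\]
The same bound for $\|u'(t)\|_{L^2}$ follows from the conservation of $\int\dot u^2+(u')^2+Vu^2$ and from $|V|\lesssim P$.
\end{proof}

\subsection{Proof of the abstract theorem}
(1) Let $Z_\nu$ be the space of $\psi\in C([0,\infty);\tE)$ with finite norm $\sup e^{-\nu t}\|\psi(t)\|$. Choose $\theta\in(0,1]$ with $(\ell+\theta)\eta<\lambda_d$. By Lemma \ref{lin}, the operator
\[
\cK h(t)=\int_0^te^{(t-s)L}(1-\Pi)h(s)\,ds-\int_t^\infty e^{(t-s)L}\Pi h(s)\,ds
\]
is bounded on $Z_\nu$, uniformly for $\eta\le\nu\le(\ell+\theta)\eta$. We require $\epsilon\|\cK\|\le\frac12$ on all these spaces.

By Duhamel's formula, $\psi\in Z_\eta$ is a solution with $(1-\Pi)\psi(0)=y$ if and only if
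\begin{equation}\label{LP}
\psi=e^{tL}y+\cK\cN(\psi).
\end{equation}
The right hand side is a contraction on $Z_\eta$. Call its fixed point $\psi_y$ and put $g(y)=\alpha(\psi_y(0))$. This gives the characterization of the data, formula \eqref{alpha}, $g(0)=0$ and the Lipschitz bound $C\epsilon$.

The Picard iterates starting from $0$ converge uniformly for bounded $y$. If $y_j\wk0$, then by induction, (HN) and dominated convergence, each iterate tends weakly to $0$ at each time. Hence $g(y_j)\to0$.

For the regularity we use the scale $Z_\nu$ as in \cite{VG}. Formal differentiation of \eqref{LP} gives
\[
(1-\cK D\cN(\psi_y))\psi_y^{(1)}=e^{tL},\qquad (1-\cK D\cN(\psi_y))\psi_y^{(l)}=\cK R_l\quad(2\le l\le\ell).
\]
Here $R_l$ is a sum of terms $D^j\cN(\psi_y)(\psi_y^{(l_1)},\dots,\psi_y^{(l_j)})$ with $j\ge2$ and $l_1+\dots+l_j=l$. These equations define $l$-linear maps $\psi^{(l)}_y:Y^l\to Z_{l\eta}$, bounded uniformly in $y$. By (HN), the first order Taylor remainder of each $D^j\cN$, $j\ge0$, at an increment $h$ is $O(\|h\|^{1+\theta})$. For $j\ge1$, $D^j\cN$ is also Lipschitz and $\theta$-H\"older. Subtract the equations at $y+h$ and at $y$, and invert $1-\cK D\cN(\psi_y)$. By induction on $l$, with $\psi^{(0)}_y=\psi_y$, we obtain
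\begin{align*}
\psi_{y+h}^{(l)}-\psi_y^{(l)}-\psi_y^{(l+1)}h&=O(\|h\|^{1+\theta})&&\text{in }Z_{(l+1+\theta)\eta},\quad0\le l<\ell,\\
\psi_{y+h}^{(\ell)}-\psi_y^{(\ell)}&=O(\|h\|^{\theta})&&\text{in }Z_{(\ell+\theta)\eta}.
\end{align*}
Evaluation at $t=0$ shows that $g$ is $C^\ell$.

(2) As in the instability proof of \cite{HH}, consider for $t\le0$ the equation
\[
\psi(t)=\sum c_ie^{\lambda_it}\mathbf e_i+\int_0^te^{(t-s)L}\Pi\cN(\psi)\,ds+\int_{-\infty}^te^{(t-s)L}(1-\Pi)\cN(\psi)\,ds,
\]
in the space of continuous functions with norm $\sup_{t\le0}e^{-\eta t}\|\psi(t)\|_X$. Both integral operators are bounded on this space. The map $\psi\mapsto\cN(\psi)$ is $C^1$ on it and has zero derivative at $0$. The implicit function theorem gives a solution for small $c$, and we put $\sigma(c)=\psi(0)$. \qed

\section{Application of the abstract result to the Yang-Mills equation}\label{Sec3}

We use Theorem \ref{thstat}, whose proof in the appendix is independent of the results of this section. Put $f(W)=W^3-W$ and
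\[
V_n=P(3W_n^2-1),\qquad \cA_n=-\partial_x^2+V_n,\qquad q_n(u)=\int(u')^2+V_nu^2 .
\]

\subsection{Study of the operators $\cA_n$}
Since $x^2V_\infty\to-1<-\frac14$ as $x\to+\infty$, Kneser's oscillation criterion shows that $\cA_\infty$ has infinitely many negative eigenvalues. For finite $n$ we count them by nodal comparison, a familiar tool for such equations (see for instance \cite{VBLS}).

Let $\mu=P^{-1/2}$. If $w''=Pf(w)$ and $J=\mu w'$, then $J'=\mu'w'+f(w)/\mu$. Differentiating again and using \eqref{P}, we find
\begin{equation}\label{J}
J''=\Big(P(3w^2-1)+\frac{\mu''}\mu\Big)J,\qquad \frac{\mu''}\mu=\frac{4r-3}{4r^4}>0 .
\end{equation}

\begin{proposition}\label{index}
Let $0\le n<\infty$, and let $z_1,\dots,z_n$ be the zeros of $W_n$.
\begin{enumerate}
\item $\cA_n$ has exactly $n$ negative eigenvalues, and $q_n(u)>0$ for every nonzero $u\in\tH$ orthogonal to $\phi_1,\dots,\phi_n$.
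\item If $(u,v)\in\cE$ and $u(z_1)=\dots=u(z_n)=0$, then $E(u,v)\ge E_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $W_n''=P(W_n^2-1)W_n$. For $u\in C_0^\infty(\R\setminus\{z_1,\dots,z_n\})$ this gives
\begin{equation}\label{picone}
\int(u')^2+P(W_n^2-1)u^2=\int W_n^2\big((u/W_n)'\big)^2\ge0 .
\end{equation}
By density the left hand side is nonnegative for all $u\in\tH$ vanishing at the $z_i$. By the energy formula \eqref{En} of the appendix,
\[
E(u,0)-E_n=\int(u')^2+P(W_n^2-1)u^2+\frac P2(u^2-W_n^2)^2,
\]
and (2) follows. We also get $q_n(u)\ge2\int PW_n^2u^2$ for $u$ vanishing at the $z_i$. Hence a subspace of $\tH$ on which $q_n\le0$ has dimension at most $n$.

Let $n\ge1$ and $J=\mu W_n'$. Integrating $W_n''=Pf(W_n)$ from either end, we find $J,J'=O(e^{x/2})$ at $-\infty$, and $J=O(1)$, $J'=O(1/x)$ at $+\infty$. Choose a zero of $J$ between any two consecutive zeros of $W_n$. These points cut $\R$ into $n$ intervals $I$. The functions $J1_I$ belong to $\tH$, and by \eqref{J}
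\[
q_n(J1_I)=-\int_I\frac{\mu''}\mu J^2<0 .
\]
So $q_n$ is negative definite on a space of dimension $n$. By density of $C_0^\infty$ and the min-max principle, $\cA_n$ has exactly $n$ negative eigenvalues. If $u\neq0$ were orthogonal to the $\phi_i$ with $q_n(u)\le0$, then $q_n\le0$ on the span of $u,\phi_1,\dots,\phi_n$, which has dimension $n+1$.
\end{proof}

\begin{lemma}\label{coer}
Let $n<\infty$. There are $c,C>0$ such that for $(u,v)\in\cE$ with $|u|_*\le c$,
\[
E(W_n+u,v)-E_n\ge c|u|_*^2-C\sum_{i\le n}\langle u,\phi_i\rangle^2 .
\]
\end{lemma}

\begin{proof}
Let $q^R(u)=\int\big((u')^2+P(W_n^2-1)u^2\big)+2\int_{|x|<R}PW_n^2u^2$. We claim that for some $R$,
\begin{equation}\label{qR}
q^R(u)+R\sum\langle u,\phi_i\rangle^2\ge R^{-1}\|u\|_{\tH}^2 .
\end{equation}
Otherwise there are unit vectors $u_R$ violating \eqref{qR}, with $u_R\wk u$ along a sequence $R\to\infty$. The form $\int P(1-W_n^2)u^2$ is weakly continuous on $\tH$, because $W_n^2\to1$ at $+\infty$ and $P$ decays exponentially at $-\infty$. Since $q^R$ increases to $q_n$, we get $\langle u,\phi_i\rangle=0$ and $q_n(u)\le0$. So $u=0$ by Proposition \ref{index}. But then $\|u_R'\|_{L^2}\to0$ and $u_R(0)\to0$, a contradiction.

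Expanding the energy, we find
\begin{align*}
E(W_n+u,v)-E_n&=\int v^2+(u')^2+P(W_n^2-1)u^2+\frac P2u^2(2W_n+u)^2\\
&\ge q^R(u)-C_R|u|_*\|u\|_{\tH}^2 .
\end{align*}
We conclude by \eqref{qR} and \eqref{sob}.
\end{proof}

\subsection{Proof of Theorem \ref{threl}}

\subsubsection{Radiation at the horizon}
Let $W$ be the solution with data $\psi\in\cE$. Put $\Phi=-Pf(W)$ and $b_\pm=\dot W\pm W'$. By \eqref{sob},
\begin{equation}\label{Phi}
|\Phi|+P(1+W^2)\lesssim\sqrt P\lesssim e^{x/2},
\end{equation}
with constants depending only on the energy. D'Alembert's formula gives
\begin{equation}\label{transport}
b_\pm(t,x)=b_\pm(0,x\pm t)+\int_0^t\Phi(s,x\pm(t-s))\,ds .
\end{equation}
By \eqref{Phi} we can integrate along the characteristics up to $x=-\infty$. Thus there are $\beta_\pm\in L^2_{loc}(\R)$ with
\begin{equation}\label{hor}
b_\pm(t,x)=\beta_\pm(t\pm x)\mp\int_{-\infty}^x\Phi(t\pm(x-y),y)\,dy .
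\end{equation}
For a bounded interval $I$ it follows that
\begin{equation}\label{flux}
\int_I\beta_\pm^2=\lim_{t\to\pm\infty}\int_{t\pm x\in I}b_\pm(t,x)^2\,dx\le2E(\psi).
\end{equation}
Hence $\beta_\pm\in L^2(\R)$. The next lemma plays the role of the channels of energy of \cite{DKM}.

\begin{lemma}\label{rigid}
If $\beta_+=\beta_-=0$, then $W$ is stationary.
\end{lemma}

\begin{proof}
By \eqref{hor}, $|\dot W|+|W'|\lesssim e^{x/2}$. So there is a constant $a$ with $|W(t,x)-a|\lesssim e^{x/2}$ for all $t$. Let $D(x)=\sup_{t,t'}|W(t,x)-W(t',x)|$. Integrating the expression for $W'=\frac12(b_+-b_-)$ given by \eqref{hor}, and using \eqref{Phi}, we get
\[
D(x)\lesssim\int_{-\infty}^x(x-y)e^{y/2}D(y)\,dy .
\]
Gronwall's lemma gives $D=0$.
\end{proof}

\begin{lemma}\label{local}
As $t\to+\infty$, and as $t\to-\infty$, $S(t)\psi$ converges in $H^1_{loc}\times L^2_{loc}$ to a stationary solution. The energies $E_\pm(\psi)$ of the two limits satisfy $E_\pm(\psi)\le E(\psi)$. If both equal $E(\psi)$, then $\psi$ is stationary.
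\end{lemma}

\begin{proof}
Let $t_j\to+\infty$ and $S(t_j)\psi\wk\zeta$. Since $\beta_\pm(t_j+\cdot)\to0$ in $L^2_{loc}$, Proposition \ref{flow} allows us to pass to the limit in \eqref{hor}. This shows that the convergence holds in $H^1_{loc}\times L^2_{loc}$, and that the solution with data $\zeta$ has $\beta_\pm=0$. By Lemma \ref{rigid}, $\zeta$ is stationary.

The curve $W(t)$ is continuous and relatively compact for $|\cdot|_*$, so its set of limit points is connected. This set is countable by Theorem \ref{thstat}, hence it is one point. The case $t\to-\infty$ is the same. Finally \eqref{flux} gives $E_\pm(\psi)+\frac12\|\beta_\pm\|_{L^2}^2\le E(\psi)$, and Lemma \ref{rigid} gives the last claim.
\end{proof}

\subsubsection{Weighted energies}
For $T\ge1$ and $\kappa\in\{1,\frac32\}$ let
\[
\chi(x)=\sgn(x)\min(1,|x/T|^\kappa),\qquad Q_T^\kappa(\psi)=\int(e+\chi p)\,dx .
\]
Writing $e+\chi p=(1-|\chi|)e+|\chi|(e+\sgn(x)p)$, we see that
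\begin{equation}\label{dens}
\max\big(e_\inn,(1-|\chi|)e\big)\le e+\chi p\le2e_\inn+(1-|\chi|)e .
\end{equation}
Solutions satisfy
\begin{equation}\label{cons}
\partial_te=\partial_xp,\qquad \partial_tp=\partial_x(e-2U)+\frac{P'}PU .
\end{equation}
Let $T=T_0+t$ with $T_0\ge1$ and $t\ge0$. On $|x|<T$ we have $\partial_t\chi=-\frac xT\chi'$ and $\chi=\frac x\kappa\chi'$. On $|x|>T$ the weight is locally constant and $\chi P'\le0$. Therefore
\begin{equation}\label{dQ}
\frac d{dt}Q_T^\kappa(S(t)\psi)\le\int_{|x|<T}\chi'\Big[\Big(2+\frac{xP'}{\kappa P}\Big)U-e-\frac xTp\Big]dx .
\end{equation}
The computation is valid for $C_0^\infty$ data. Its integrated form extends to $\cE$ by density.

\begin{proof}[Proof of Theorem \ref{threl}]
Let $W_*$ be the limit at $+\infty$ given by Lemma \ref{local}, with densities $e_*,U_*$. For $\kappa=1$, \eqref{dQ} gives
\[
\frac d{dt}\big(TQ_T^1\big)\le2\int_{|x|>T}e+\int_{|x|<T}\Big(2+\frac{xP'}P\Big)U .
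\]
Since $|p|\le e$, the energy in $|x|>T_0+t$ is nonincreasing. So the first term is at most $2\int_{|x|>T_0}e(\psi)$.

The second term tends to $\int(2+xP'/P)U_*$. Indeed $U\to U_*$ locally uniformly; at $+\infty$ the weight tends to $0$ while $\int U\le E(\psi)$; and at $-\infty$ the integrand is $O(|x|P^{1/3})$ by \eqref{sob}. Apply the second identity in \eqref{cons} to $W_*$, multiply by $x$ and integrate. This gives $\int(2+xP'/P)U_*=\int e_*$. Hence
\[
\limsup_{t\to\infty}Q^1_{T_0+t}(S(t)\psi)\le\int e_*+2\int_{|x|>T_0}e(\psi).
\]
The contribution of $|x|<R$ to the left hand side tends to $\int_{|x|<R}e_*$. Using \eqref{dens} and letting $T_0\to\infty$, we obtain
\begin{equation}\label{tails}
\limsup_{t\to\infty}\ \max\Big(\int_{|x|>R}e_\inn,\ (1-\theta)\int_{R<|x|<\theta t}e\Big)\le\int_{|x|>R}e_* .
\end{equation}
The right hand side tends to $0$ as $R\to\infty$. With Lemma \ref{local} this proves the theorem.
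\end{proof}

\subsection{A Lyapunov functional}
The exponent $\kappa=\frac32$ gives an estimate which is uniform in the data.

\begin{proposition}\label{lyap}
There is $C_0>0$ such that, with $\cQ_T=\exp(C_0T^{-1/2})Q_T^{3/2}$, the function $t\mapsto\cQ_{1+t}(S(t)\psi)$ is nonincreasing on $[0,\infty)$ and tends to $E_+(\psi)$, for every $\psi\in\cE$.
\end{proposition}

\begin{proof}
For $|x|<T$ we have $e+\frac xTp\ge U$. So the bracket in \eqref{dQ} is at most $(1+\frac{2xP'}{3P})U$. By \eqref{P} this is at most $U$, and it is nonpositive outside a fixed compact set. On that set $\chi'\lesssim T^{-3/2}$. Hence
\[
\frac d{dt}Q_T^{3/2}\le CT^{-3/2}\int U\le CT^{-3/2}Q_T^{3/2},
\]
and $C_0=2C$ gives the monotonicity.

By \eqref{dens}, the contribution of $|x|>R$ to $Q^{3/2}_{1+t}$ is nonnegative and at most
\[
2\int_{|x|>R}e_\inn+\int_{R<|x|<\theta t}e+(1-\theta^{3/2}+o(1))E(\psi).
\]
We use \eqref{tails} and let $t\to\infty$, $R\to\infty$, $\theta\to1$, in this order.
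\end{proof}

\begin{lemma}\label{comp}
Let $\psi^j\rel\psi$.
\begin{enumerate}
\item $S(t)\psi^j\rel S(t)\psi$ for every $t\ge0$.
\item $\limsup E_+(\psi^j)\le E_+(\psi)$.
\item If $t_j\to\infty$ and $S(t_j)\psi^j\wk\zeta$, then $E(\zeta)\le E_+(\psi)$. In case of equality, $S(t_j)\psi^j\rel\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
At time $0$, $b_\pm^j\to b_\pm$ in $L^2(\pm x>-R)$ for every $R$. By Proposition \ref{flow} and \eqref{Phi}, $\Phi^j\to\Phi$ in $L^1([0,t];L^2)$. So \eqref{transport} gives the same convergence of $b^j_\pm$ at time $t$. The functions $W^j(t)-W^j(0)$ are bounded in $H^1\subset L^\infty$ and converge pointwise, hence in $L^4_P$. This proves (1).

By (1), \eqref{tight} and \eqref{dens}, $\cQ_{1+t}(S(t)\psi^j)\to\cQ_{1+t}(S(t)\psi)$ for each fixed $t$. Proposition \ref{lyap} then gives (2). It also gives $\limsup\cQ_{1+t_j}(\zeta^j)\le E_+(\psi)$ for $\zeta^j=S(t_j)\psi^j$. The weights $\chi$ with $T=1+t_j$ tend to $0$ locally uniformly. Writing $\zeta^j=\zeta+(u_j,v_j)$, we obtain from \eqref{dens} and the weak convergence that for every $R$
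\[
\int_{|x|<R}e(\zeta)+\limsup_{j\to\infty}\Big(\int_{|x|<R}\big(v_j^2+(u_j')^2\big)+\int_{|x|>R}e_\inn(\zeta^j)\Big)\le E_+(\psi).
\]
Letting $R\to\infty$ gives (3).
\end{proof}

\subsection{The dynamics near a stationary solution}
Let $n\le\infty$. The difference $u=W-W_n$ solves $\ddot u+\cA_nu=-P(3W_nu^2+u^3)$. Take $\omega\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and for $0<\delta\le1$ put
\[
N(u)=-P(3W_nu^2+u^3)\,\omega(P^{1/4}u/\delta).
\]
Then $N(u)=P^{1/4}h(x,P^{1/4}u)$ with $h(x,z)=-(3W_nP^{1/4}z^2+z^3)\omega(z/\delta)$. We have $|h|\lesssim\delta^2$ and $|\partial_zh|\lesssim\delta$, and each $\partial_z^lh$ is bounded. Since
\[
\|P^{(l+1)/4}u_1\cdots u_l\|_{L^2}\le\|u_1\|_{L^2_P}|u_2|_*\cdots|u_l|_*,
\]
Taylor's formula shows that $N:\tH\to L^2$ is smooth with bounded derivatives. If $u_j\wk0$, then $N(u_j)$ is bounded in $L^2$ and tends to $0$ locally uniformly. Thus (HN) holds with $\epsilon=C\delta$.

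For admissible $d,\ell,\eta$ and small $\delta$, Theorem \ref{thabs} provides the $C^\ell$ map
\[
G:\cE\to\R^d,\qquad G(\psi)=\alpha(\psi-\Psi_n)-g\big((1-\Pi)(\psi-\Psi_n)\big).
\]
It is a submersion, because $G(\psi+\sum c_i\mathbf e_i)=G(\psi)+c$. We call $\psi$ \emph{trapped} if $|W(t)-W_n|_*\le\delta$ for all $t\ge0$. In that case $u$ is a bounded solution of \eqref{AWE} on $[0,\infty)$, so
\begin{equation}\label{trap}
\psi\text{ trapped}\quad\Longrightarrow\quad G(\psi)=0 .
\end{equation}

In the rest of this subsection $n$ is finite and $d=n$. Then $\lambda_{d+1}=0$ by Proposition \ref{index}, so every $\ell$ is admissible. For $n=0$ we put $\Pi=0$ and $G=0\in\R^0$.

\begin{proposition}\label{dich}
Let $\delta$ be small enough. For every $\Lambda$ there is $\rho>0$ such that each $\psi$ with $\|\psi\|_\cE\le\Lambda$ and $\|\psi-\Psi_n\|_\inn<\rho$ satisfies one of the following:
\begin{itemize}
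\item[(a)] $G(\psi)=0$, $\psi$ is trapped, and $\psi\in\cM_n^+$;
\item[(b)] $G(\psi)\ne0$ and $E_+(\psi)<E_n$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{thstat} we may assume that $W_n$ is the only stationary solution of finite energy with $|W-W_n|_*\le\delta$. Then trapped data satisfy (a). If the proposition fails, there are $\psi^j\rel\Psi_n$ which are not trapped and do not satisfy (b).

Let $t_j$ be the first time at which $|W^j(t)-W_n|_*=\delta$. By Proposition \ref{flow} and \eqref{sob}, $t_j\to\infty$. Along a subsequence, $S(t_j)\psi^j\wk\zeta=(W_n+u,v)$ with $|u|_*=\delta$. In particular $\zeta$ is not stationary. For $t\le0$ the solution with data $\zeta$ stays within $\delta$ of $W_n$, so $E_-(\zeta)=E_n$. Lemmas \ref{local} and \ref{comp}(3) give
\[
E_n=E_-(\zeta)\le E(\zeta)\le E_+(\Psi_n)=E_n .
\]
By the same lemmas, $S(t_j)\psi^j\rel\zeta$ and $E_+(\zeta)<E_n$. Since $E_+$ is invariant under the flow, Lemma \ref{comp}(2) gives $E_+(\psi^j)<E_n$ for large $j$. For $n=0$ this is absurd.

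For $n\ge1$ it forces $G(\psi^j)=0$, because (b) fails. The solution of \eqref{AWE} with data $\psi^j-\Psi_n$ then satisfies \eqref{alpha}, and it equals $W^j-W_n$ up to time $t_j$. Since $|N|\lesssim\delta^2$ pointwise, we get $|\alpha(u,v)|\lesssim\delta^2$ in the limit. The reversed data $(W_n+u,-v)$ are trapped, so also $|\alpha(u,-v)|\lesssim\delta^2$. Hence $|\langle u,\phi_i\rangle|\lesssim\delta^2$. Lemma \ref{coer} yields
\[
0=E(\zeta)-E_n\ge c\delta^2-C\delta^4
\]
with $c,C$ independent of $\delta$. This is false for small $\delta$.
\end{proof}

\begin{corollary}\label{drop}
Let $n<\infty$ and $\psi^j\rel\psi\in\cM_n^\pm$. For large $j$, either $\psi^j\in\cM_n^\pm$ (with the same sign) or $E_+(\psi^j)<E_n$.
\end{corollary}

\begin{proof}
By symmetry take the sign $+$. All the orbits lie in a ball of some radius $\Lambda$. Choose $T$ with $\|S(T)\psi-\Psi_n\|_\inn<\rho$. By Lemma \ref{comp}(1), Proposition \ref{dich} applies to $S(T)\psi^j$ for large $j$.
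\end{proof}

We now use $G$ as a coordinate. The map
\[
\Theta(y,c)=\Psi_n+y+\sum_{i\le n}(g_i(y)+c_i)\mathbf e_i
\]
is a $C^\ell$ diffeomorphism from $(Y\cap\cE)\times\R^n$ onto $\cE$, and $G(\Theta(y,c))=c$. A \emph{box} is a set $\cB=\Theta(\cC\times\{|c|<\rho\})$, with $\cC$ open and convex, all of whose points satisfy (a) or (b).

\begin{lemma}\label{box}
For every compact $K\subset\cM_n^+$ there are a box $\cB$ and a time $T$ with $S(T)K\subset\cB$.
\end{lemma}

\begin{proof}
Choose $\Lambda'$ such that $\|(1-\Pi)(S(t)\psi-\Psi_n)\|_\cE<\Lambda'$ for all $\psi\in K$ and all $t$. Let
\[
\cC=\{y\in Y\cap\cE:\ \|y\|_\cE<\Lambda',\ \|y\|_\inn<\rho\},\qquad\cB=\Theta(\cC\times\{|c|<\rho\}).
\]
As $\rho\to0$, the set $\cB$ stays bounded in $\cE$. It shrinks to $\Psi_n$ for $\|\cdot\|_\inn$, because $g(y_j)\to0$ when $y_j\wk0$. So $\cB$ is a box for small $\rho$.

It remains to show that $S(t_j)\psi^j\rel\Psi_n$ whenever $\psi^j\to\psi$ in $K$ and $t_j\to\infty$. We may assume that $S(t_j)\psi^j\wk\zeta$. Repeat the proof of Corollary \ref{drop} with an arbitrarily small $\delta'$ in place of $\delta$. Case (b) is excluded, so $|W^j(t_j)-W_n|_*\le\delta'$ for large $j$. Thus $\zeta=(W_n,v)$. Lemma \ref{comp}(3) gives $v=0$ and the required convergence.
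\end{proof}

\subsection{Proof of Theorem \ref{Mainth}}

\subsubsection{The manifolds}
Let $n<\infty$ and $\psi\in\cM_n^+$. For some $T$, the point $S(T)\psi$ lies in a box $\cB$, and
\[
\cM_n^+\cap\cB=\{G=0\}\cap\cB=\Theta(\cC\times\{0\}).
\]
Since $S(T)$ is a diffeomorphism preserving $\cM_n^+$, this set is a $C^\ell$ submanifold of codimension $n$ near $\psi$. As $\psi$ and $\ell$ are arbitrary, it is a $C^\infty$ submanifold. Lemma \ref{box} applied to two points shows that it is path connected. The same holds for $\cM_n^-=-\cM_n^+$.

The set $\cM_\infty=\{E_+\ge\frac12\}$ is closed by Lemma \ref{comp}(2). Given $d$, construct $G$ at $W_\infty$ with $\ell=1$. By \eqref{trap}, $\cM_\infty$ is covered by the submanifolds $\{G\circ S(T)=0\}$, $T\in\N$. This proves (1).

\subsubsection{Odd spheres}

\begin{lemma}\label{genpos}
Let $\Sigma$ be a countable union of $C^1$ submanifolds of finite codimensions $>n$ in a separable Banach space. The linear maps $\gamma$ from $\R^{n+1}$ to this space with $\gamma(S^n)\cap\Sigma=\emptyset$ are dense.
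\end{lemma}

\begin{proof}
The set $\Sigma$ is covered by countably many graphs of Lipschitz maps $h:Y'\to\R^d$, where $d>n$ and $Y'\oplus\R^d$ is a splitting of the space. The $\gamma$ for which $\gamma(S^n)$ meets a given graph form a closed set. By Baire's theorem it suffices to show that this set has empty interior.

Fix the component $\gamma_1$ of $\gamma$ in $Y'$, and let $B$ be its component in $\R^d$. Suppose that $B\xi=h(\gamma_1\xi)$ for some $\xi\in S^n$. Then $B=B_0+h(\gamma_1\xi)\xi^{T}$ with $B_0\xi=0$. The pairs $(\xi,B_0)$ form a manifold of dimension $n+dn<d(n+1)$, on which this expression is locally Lipschitz. So these $B$ form a null set.
\end{proof}

By (1) and Lemma \ref{genpos}, for each $n$ there is an odd continuous map $S^n\to\cM_{\le n}$.

Call a set $B\subset S^n$ \emph{one-sided} if $\overline B\cap(-B)=\emptyset$. Then $h_B=\dist(\cdot,-B)-\dist(\cdot,B)$ is odd and continuous, and it has no zero in $B\cup(-B)$. We put $h_\emptyset=0$. We use the Borsuk-Ulam theorem in the following form: any $n$ odd continuous real functions on $S^n$ have a common zero.

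\begin{lemma}\label{mono}
The sequence $E_n$ is strictly increasing.
\end{lemma}

\begin{proof}
Fix $n\le k<\infty$. Let $c_1,\dots,c_l$ be the distinct values among $E_0,\dots,E_k$ which are $\ge E_n$. We claim that $l\ge k+1-n$.

Suppose that $l+n\le k$, and let $\gamma:S^k\to\cM_{\le k}$ be odd and continuous. Let $B_i$ be the union of the sets $\gamma^{-1}(\cM_j^+)$ with $E_j=c_i$. It is one-sided by Corollary \ref{drop}. For each $T\in\N$, the Borsuk-Ulam theorem gives $\xi_T\in S^k$ such that all $h_{B_i}(\xi_T)$ vanish and the first component of $S(T)\gamma(\xi_T)$ vanishes at the $n$ zeros of $W_n$. Along a subsequence, $\xi_T\to\xi$ and $S(T)\gamma(\xi_T)\wk\zeta$. Since all $h_{B_i}(\xi)$ vanish, $E_+(\gamma(\xi))<E_n$. But Proposition \ref{index}(2) and Lemma \ref{comp}(3) give $E_n\le E(\zeta)\le E_+(\gamma(\xi))$. This proves the claim.

For $n=0$ the claim says that $E_0,\dots,E_k$ are distinct. For general $n$ it then says that at most $n$ of them lie below $E_n$. By induction on $n$, exactly $n$ of them do.
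\end{proof}

With Lemma \ref{mono}, Corollary \ref{drop} takes the following form:
\begin{equation}\label{upper}
\psi^j\in\cM_k^\pm,\quad\psi^j\rel\psi\qquad\Longrightarrow\qquad\psi\in\cM_k^\pm\cup\bigcup_{k<n\le\infty}\cM_n .
\end{equation}

\begin{lemma}\label{key}
Let $\gamma:S^n\to\cM_{\le n}$ be odd and continuous, and let $K_j^\pm=\gamma^{-1}(\cM_j^\pm)$. Then $K_n^+$ is compact, and it meets both $\overline{K_k^+}$ and $\overline{K_k^-}$ for every $k<n$.
\end{lemma}

\begin{proof}
By \eqref{upper}, $K_n^+$ is closed and every $K_j^+$ is one-sided. Suppose that $K_n^+\cap\overline{K_k^\pm}=\emptyset$ for one of the signs. By symmetry $K_n^-\cap\overline{K_k^\mp}=\emptyset$, so $B=K_n^+\cup K_k^\mp$ is one-sided. Then the $n$ functions $h_B$ and $h_{K_j^+}$, $j<n$, $j\ne k$, have no common zero on $S^n$. This contradicts the Borsuk-Ulam theorem.
\end{proof}

\subsubsection{Transversal discs and connecting orbits}
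We prove (3). By symmetry we may assume that the submanifold $D$ meets $\cM_n^+$ transversally at a point $\psi$. We shall deform an odd sphere until it meets $\cM_n^+$ only along pieces of $D$.

Take $\gamma$ as in Lemma \ref{key} and put $K=K_n^+$. By Lemma \ref{box}, after applying some $S(T)$ to $\gamma$ and to $D$, we may assume that $\gamma(K)\cup\{\psi\}$ lies in a box $\cB=\Theta(\cC\times\{|c|<\rho\})$. By transversality, $D$ contains a set $\{\Theta(y_1(c),c):|c|<\rho'\}$, where $\rho'\le\rho$ and $y_1$ is continuous with values in $\cC$.

Choose an open neighborhood $O$ of $K$, disjoint from $-O$, on which $\gamma(\xi)=\Theta(y_0(\xi),c(\xi))$ with $y_0(\xi)\in\cC$ and $|c(\xi)|<\rho'$. Let $\vartheta:S^n\to[0,1]$ be continuous, supported in $O$ and equal to $1$ near $K$. Put
\[
\tilde\gamma(\xi)=\Theta\big((1-\vartheta(\xi))y_0(\xi)+\vartheta(\xi)y_1(c(\xi)),\ c(\xi)\big),\qquad\xi\in O .
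\]
Extend $\tilde\gamma$ to $-O$ by oddness, and by $\gamma$ elsewhere. It is odd and continuous, and $\tilde\gamma(O)\subset\cB$ because $\cC$ is convex. The coordinate $c$ is unchanged. By the alternative (a), (b) and Lemma \ref{mono}, $\tilde\gamma$ therefore takes values in $\cM_{\le n}$, and $\tilde\gamma^{-1}(\cM_n^+)=K$. By Lemma \ref{key}, every neighborhood of $K$ contains points which $\tilde\gamma$ maps to $\cM_k^+$, and points which it maps to $\cM_k^-$. Near $K$, the values of $\tilde\gamma$ lie in $D$. This proves (3).

For (4), let $k<n$ and take $D=\{\Psi_n+\sigma(c):|c|<\rho\}$, with $\sigma$ from Theorem \ref{thabs}(2) and $\rho$ small. For $t\le0$ the corresponding solutions of \eqref{AWE} satisfy $|u|_*\le\delta$. So they give solutions of \eqref{YM} which tend to $\Psi_n$ in $\cE$ as $t\to-\infty$. The derivative of $G(\Psi_n+\sigma(c))$ at $c=0$ is the identity, so $D$ is transversal to $\cM_n^+$ at $\Psi_n$. By (3), $D$ meets $\cM_k^+$ and $\cM_k^-$.

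Conversely, a solution as in (4) has $E(\psi)=E_-(\psi)=E_n$. By Lemma \ref{local}, $E_k=E_+(\psi)<E_n$, and so $k<n$.

\subsubsection{The closures}
The inclusion $\subset$ in (2) follows from \eqref{upper}. Applying (3) to small discs gives $\cM_n\subset\overline{\cM_k^\pm}$ for $k<n<\infty$. It remains to prove that
\begin{equation}\label{last}
\cM_\infty\subset\overline{\cM_n^+}\qquad\text{for every finite }n\ge1 .
\end{equation}
To do so we send in a small wave from the horizon side, timed to arrive when the given solution has almost relaxed to $0$.

Let $\cY=\{\varphi\in H^1(\R):\varphi=0\text{ on }[0,\infty)\}$. For $\varphi\in\cY$ let $\iota_T\varphi=(\varphi(\cdot+T),-\varphi'(\cdot+T))$. Then $\|\iota_T\varphi\|_\cE\lesssim\|\varphi\|_{H^1}$, uniformly in $T$. Let $\Box^{-1}$ be the retarded inverse of $\partial_t^2-\partial_x^2$. It preserves the property of vanishing for $x>t$, and
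\begin{equation}\label{ret}
\|(\Box^{-1}h,\partial_t\Box^{-1}h)(t)\|_X\lesssim\int_{-\infty}^t(1+t-s)\|h(s)\|_{L^2}\,ds .
\end{equation}
Consider the equation
\begin{equation}\label{waveop}
Z=\varphi(x-t)-\Box^{-1}\big(Pf(Z)\big)
\end{equation}
for functions $Z$ which vanish for $x>t$, with $(Z,\dot Z)$ bounded in $X$ as $t\to-\infty$. On $\{x\le t\}$ we have $P\lesssim e^t$. By \eqref{ret}, equation \eqref{waveop} is therefore a contraction on $(-\infty,t_0]$ for $t_0$ sufficiently negative, uniformly for bounded $\varphi$. It has a unique solution, which extends to a global solution of \eqref{YM}. The map $\Omega:\cY\to\cE$, $\Omega(\varphi)=(Z,\dot Z)(0)$, is odd and smooth.

\begin{lemma}\label{glue}
Let $\psi\in\cM_\infty$, $\varphi_j\to\varphi$ in $\cY$ and $T_j\to\infty$. Then
\[
S(T_j)(\psi+\iota_{T_j}\varphi_j)\rel\Omega(\varphi).
\]
\end{lemma}

\begin{proof}
Let $W$ and $W^j$ be the solutions with data $\psi$ and $\psi+\iota_{T_j}\varphi_j$. For $t\ge-T_j$ put $Z^j(t)=(W^j-W)(T_j+t)$. By finite speed of propagation, $Z^j=0$ for $x>t$. We have
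\[
Z^j=\varphi_j(x-t)-\Box^{-1}h^j,\qquad h^j(t)=1_{t\ge-T_j}P\big(f(W^j)-f(W)\big)(T_j+t),
\]
and $|h^j|\lesssim e^{x/2}1_{x\le t}$ by \eqref{Phi}. Along a subsequence, $Z^j\to Z$ locally uniformly. Since $W(T_j+\cdot)\to0$, we get $h^j\to Pf(Z)$ pointwise. By \eqref{ret} and dominated convergence, $Z$ is the solution of \eqref{waveop}, and $(Z^j,\dot Z^j)(0)\to\Omega(\varphi)$ in $X$. We conclude because $S(T_j)\psi\rel0$.
\end{proof}

\begin{lemma}\label{transv}
Let $n<l\le\infty$. Then $\Omega^{-1}(\cM_l)$ is covered by countably many $C^1$ submanifolds of $\cY$ of codimension $n+1$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat those $\varphi$ with $S(t)\Omega(\varphi)\rel\Psi_l$. We construct $G$ at $W_l$, with $d=n+1$ and $\ell=1$.

For $\varrho\in\cY$, solve $u=\varrho(x-t)-\Box^{-1}(V_lu)$ in the same class as \eqref{waveop}, and put $H\varrho=(u,\dot u)(0)$. Then $\alpha_i(H\varrho)=e^{-\lambda_it}\alpha_i(u(t),\dot u(t))$ for all $t$. As $t\to-\infty$, the difference $(u,\dot u)(t)-\iota_{-t}\varrho$ tends to $0$ in $X$, and it is supported in $x\le t$. Also $\phi_i\sim C_ie^{\lambda_ix}$ at $-\infty$, with $C_i\ne0$. Passing to the limit gives
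\[
\alpha_i(H\varrho)=\frac{C_i}2\int\Big(\varrho-\frac{\varrho'}{\lambda_i}\Big)e^{\lambda_ix}\,dx=C_i\int\varrho\,e^{\lambda_ix}\,dx .
\]
The $\lambda_i$ are distinct, so there are $\varrho_1,\dots,\varrho_d\in\cY$ for which $(\alpha_i(H\varrho_j))_{i,j}$ is the identity matrix. Since $\|DG-\alpha\|\lesssim\delta$, we can fix $\delta$ such that the matrix $(DG_i(\psi)H\varrho_j)_{i,j}$ is within $\frac12$ of the identity for every $\psi\in\cE$.

Let $\Gamma_T=G\circ S(T)\circ\Omega$. Take $\varphi$ as above and let $Z$ solve \eqref{waveop}. By \eqref{trap}, $\Gamma_T(\varphi)=0$ for large $T$. The derivative of $S(T)\circ\Omega$ at $\varphi$ in the direction $\varrho_j(\cdot+T)$ is $(u_T,\dot u_T)(0)$, where $u_T$ vanishes for $x>t$ and
\[
u_T=\varrho_j(x-t)-\Box^{-1}\big(P(3Z(T+\cdot)^2-1)u_T\big).
\]
The potentials in this equation are $O(e^{x/2})$ by \eqref{Phi}, and they tend to $V_l$ pointwise as $T\to\infty$. By \eqref{ret}, Gronwall's lemma and dominated convergence, $(u_T,\dot u_T)(0)\to H\varrho_j$ in $X$. Hence $D\Gamma_T(\varphi)$ is onto for large $T$. So $\varphi$ belongs to one of the submanifolds $\{\Gamma_T=0,\ D\Gamma_T\text{ onto}\}$, $T\in\N$.
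\end{proof}

We now prove \eqref{last}. Let $\psi\in\cM_\infty$. By Lemmas \ref{genpos} and \ref{transv}, there is a linear map $\gamma_0:\R^{n+1}\to\cY$ of arbitrarily small norm such that $\gamma=\Omega\circ\gamma_0$ maps $S^n$ into $\cM_{\le n}$. Let $K=\gamma^{-1}(\cM_n^+)\subset S^n$. Take a continuous function $\vartheta$ on $S^n$ which equals $1$ near $K$ and $0$ near $-K$. For $j\in\N$ put
\begin{align*}
\gamma_j(\xi)&=S(j)\big(\psi+\iota_j\gamma_0(\xi)\big),\\
\tilde\gamma_j(\xi)&=\gamma(\xi)+\vartheta(\xi)(\gamma_j-\gamma)(\xi)-\vartheta(-\xi)(\gamma_j-\gamma)(-\xi).
\end{align*}
The maps $\tilde\gamma_j$ are odd and continuous. By Lemma \ref{glue}, $\tilde\gamma_j(\xi_j)\rel\gamma(\xi)$ whenever $\xi_j\to\xi$, also along subsequences. By Lemmas \ref{comp}(2) and \ref{mono} and the compactness of $S^n$, $\tilde\gamma_j$ takes values in $\cM_{\le n}$ for large $j$.

Lemma \ref{key} now gives $\xi_j$ with $\tilde\gamma_j(\xi_j)\in\cM_n^+$. By \eqref{upper}, all limit points of $(\xi_j)$ lie in $K$. So $\tilde\gamma_j(\xi_j)=\gamma_j(\xi_j)$ for large $j$, and therefore $\psi+\iota_j\gamma_0(\xi_j)\in\cM_n^+$. This point is at distance $O(\|\gamma_0\|)$ from $\psi$. This proves \eqref{last} and completes the proof of Theorem \ref{Mainth}. \qed

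\subsection{Proof of Corollary \ref{cor}}
For $\psi\in\cM_0$ we have $W(t)\to\pm1$ in $L^4_P$ and $W'(t)\wk0$ in $L^2$. Thus $\int U\to0$, and conservation of energy gives
\[
\int\dot W^2+(W'-W_n')^2\to E(\psi)+\int(W_n')^2 .
\]
Moreover $\int P(W^2-W_n^2)^2\to\int P(1-W_n^2)^2$. Both claims follow. \qed

\appendix
\section{Proof of Theorem \ref{thstat}}

\subsection{Local solutions}
The stationary equation is $w''=Pf(w)$. A solution is strictly convex where $w>1$ and strictly concave where $w<-1$. So a solution of finite energy satisfies $|w|\le1$. Conversely, a bounded solution on $\R$ has $w''=O(P)$. Hence $w'=O(e^x)$ at $-\infty$ and $w'=O(1/x)$ at $+\infty$, and its energy is finite. It solves the Volterra equation
\begin{equation}\label{volt}
w(x)=a+\int_{-\infty}^x(x-y)P(y)f(w(y))\,dy,\qquad a=w(-\infty).
\end{equation}
For each $a$, equation \eqref{volt} has a unique maximal solution $w_a$, which depends smoothly on $a$. For $a=0,\pm1$ it is constant. By symmetry it remains to treat $0<a<1$.

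\subsection{Basic facts}
Let $0<a<1$, $w=w_a$ and $J=\mu w'$. The zeros of $w$ are simple. If $|w|$ reaches $1$, it does so with nonzero slope, and afterwards it increases without bound. Hence $|w|<1$ up to each zero of $w$, and everywhere if $w$ is bounded. While $|w|<1$, the sign of $w''$ is opposite to that of $w$. So the zeros $z_i$ and the critical points $c_i$ alternate: $-\infty=c_0<z_1<c_1<z_2<\cdots$.

\begin{lemma}\label{finite}
The solution $w$ has finitely many zeros. If it is bounded, their number $n$ is at least $1$, $(-1)^nw'>0$ on $(c_{n-1},\infty)$, and $w\to(-1)^n$ at $+\infty$.
\end{lemma}

\begin{proof}
Suppose that there are infinitely many zeros. Then $|w|<1$ on $\R$ and $z_i\to\infty$. The function $h=J^2+w^2-\frac12w^4$ satisfies $h'=-(P'/P)J^2$, so it is nondecreasing for $x\ge0$. Since $h(c_i)\le\frac12$, it is bounded. Hence $J$ is bounded, $J'=O(1/x)$ and $\int^\infty J^2\,dx/x<\infty$. As a function of $\log x$, $J$ is thus Lipschitz and square integrable, so $J\to0$. But $h(z_i)=J(z_i)^2$ is positive and eventually nondecreasing, a contradiction.

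Now let $w$ be bounded. A positive concave function on $\R$ is constant, so $n\ge1$. On $(z_n,\infty)$ the function $(-1)^nw$ is positive and strictly concave. It therefore increases to a limit $l\in(0,1]$. If $l<1$, then $|w'|\sim l(1-l^2)/x$, which is not integrable.
\end{proof}

\subsection{The variation with respect to $a$}
The function $v=\partial_aw_a$ solves $v''=P(3w^2-1)v$ and tends to $1$ at $-\infty$. By \eqref{J},
\begin{equation}\label{wr}
(v'w-vw')'=2Pw^3v,\qquad(v'J-vJ')'=-\frac{\mu''}\mu vJ,
\end{equation}
and both Wronskians tend to $0$ at $-\infty$.

\begin{lemma}\label{sturm}
If $w$ has at least $k\ge1$ zeros, then $(-1)^{k-1}v>0$ on $(c_{k-1},z_k]$. If $w$ is bounded and has exactly $n$ zeros, then $(-1)^nv>0$ and $(-1)^nv'>0$ for large $x$.
\end{lemma}

\begin{proof}
We apply Sturm's comparison argument to \eqref{wr}. By the second identity, $v$ has a zero in each $(c_{i-1},c_i)$. So it has at least $k-1$ zeros before $c_{k-1}$. By the first identity, $w$ has a zero before the first zero of $v$, and one strictly between any two zeros of $v$. So $v$ has at most $k-1$ zeros in $(-\infty,z_k]$. This proves the first claim.

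For the second claim, multiply $w,J,v$ by $(-1)^n$. Then $J>0$ on $(c_{n-1},\infty)$ and $v<0$ on $(c_{n-1},z_n]$. Suppose that $v$ stays negative. The Wronskian $v'J-vJ'$ is nonnegative at $c_{n-1}$ and strictly increasing afterwards. Since $J$ is bounded, $(v/J)'$ is then bounded below by a positive constant for large $x$, a contradiction.

So $v$ has a first zero $x_1>z_n$, and $v'(x_1)>0$. The Wronskian $v'w-vw'$ is positive at $x_1$ and increases as long as $v>0$. Hence $v/w$ increases on $(x_1,\infty)$. There we have $v>0$ and $v'>vw'/w>0$.
\end{proof}

\subsection{Proof of the theorem}
Let $I_k$ be the set of $a\in(0,1)$ such that $w_a$ has at least $k$ zeros. It is open and contains $a_k$. On $I_k$, Lemma \ref{sturm} gives
\[
\frac{dz_i}{da}=-\frac{v(z_i)}{w'(z_i)}>0,\qquad i\le k .
\]
Suppose that a component of $I_k$ has a left endpoint $a_*>0$. As $a\downarrow a_*$, the zeros $z_1,\dots,z_k$ decrease, and they stay bounded below by \eqref{volt}. Since $|w_a|<1$ up to $z_k$, their limits are zeros of $w_{a_*}$. These limits are distinct because zeros are simple. So $a_*\in I_k$, which is absurd. Hence $I_k=(0,A_k)$ for some $A_k>0$.

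Let $w_a$ be bounded, with exactly $n$ zeros. We claim that $a=A_{n+1}$. Clearly $a\ge A_{n+1}$. By Lemmas \ref{finite} and \ref{sturm}, there is $x_0>z_n$ at which
\[
(-1)^nw_a>1/\sqrt3,\qquad(-1)^nv>0,\qquad(-1)^nv'>0 .
\]
Let $b<a$ be close to $a$. Then $w_b$ has $n$ zeros before $x_0$, and $(-1)^nw_b(x_0)>1/\sqrt3$. The difference $u=(-1)^n(w_a-w_b)$ satisfies $u(x_0)>0$, $u'(x_0)>0$ and
\[
u''=P(w_a^2+w_aw_b+w_b^2-1)u .
\]
As long as $(-1)^nw_b\ge1/\sqrt3$, $u$ is therefore convex and grows at least linearly. Thus $(-1)^nw_b$ stays below $1$ and comes down to $1/\sqrt3$ at a finite point. By concavity it then reaches $0$. So $b\in I_{n+1}$, which proves the claim.

In particular there is only one bounded solution with $n$ zeros and $a>0$, namely $W_n$. By Lemma \ref{finite}, the list of stationary solutions is complete.

The same lemma shows that $\bigcap_kI_k=\emptyset$. Hence $a_n=A_{n+1}\to0$, and $W_n\to0$ pointwise. Multiplying the equation by $W_n$ gives $\int(W_n')^2=\int PW_n^2(1-W_n^2)$. By dominated convergence, $W_n\to0$ in $\cH^1$. The same identity gives
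\begin{equation}\label{En}
E_n=\frac12\int P(1-W_n^4)\,dx ,
\end{equation}
so $E_n<\frac12=E_\infty$ for finite $n$. \qed

\end{document}
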